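\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,a4wide}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\renewcommand{\S}{\mathbb{S}}
\newcommand{\n}{\mathcal{N}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\h}{\mathcal{H}}
\newcommand{\e}{\mathbf{e}}
\newcommand{\db}{\bar\partial}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\title[Boundary regularity and singularities]{Boundary regularity and boundary singularities for the harmonic map heat flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We decide whether the full boundary regularity of minimizing harmonic maps extends to the harmonic map heat flow with smooth Dirichlet data in dimensions $m\ge3$. It does, up to and including the first singular time, if the target carries no harmonic two-spheres. This follows from a compactness theorem at the boundary and the triviality of boundary tangent flows. For general targets it does not. In every dimension $m\ge3$ we construct flows into $\S^2$, even with constant boundary values, whose first singular set is an $(m-2)$-sphere contained in the boundary.
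\end{abstract}

\maketitle

\section{Introduction}

This article concerns the harmonic map heat flow near a Dirichlet boundary. We begin with the elliptic theory. \emph{Minimizing} harmonic maps with smooth boundary values are smooth in a full neighborhood of the boundary, by a theorem of Schoen and Uhlenbeck \cite{SU}. Hardt and Lin \cite{HL} extended this to $p$-harmonic maps and Mazowiecka \cite{Maz} to biharmonic maps. In each case rescalings at a boundary point converge strongly, and their limits are shown to be constant. Without minimality, Lin \cite{Lin} obtained uniform estimates near the boundary for smooth harmonic maps into targets that carry no harmonic two-spheres.

Our setting is the following. Let $\Omega\subset\R^m$, $m\ge3$, be a smooth bounded domain, let $\n\subset\R^\ell$ be a closed smooth submanifold, and let $\vp\in C^\infty(\overline\Omega,\n)$. The \emph{harmonic map heat flow} with Dirichlet data $\vp$ is
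\begin{equation}\label{eq:flow}
 \partial_tu=(\Delta u)^\top\ \text{ in }\Omega\times(0,T),\qquad u=\vp\ \text{ on }\partial\Omega\times(0,T),
\end{equation}
where $T<\infty$ and $\top$ denotes the projection onto $T_u\n$. In particular $|\partial_tu-\Delta u|\le C_\n|\nabla u|^2$. For a solution that is smooth on $\overline\Omega\times[0,T)$, a point $x\in\overline\Omega$ is \emph{regular} if $\nabla u$ is bounded near $(x,T)$, and \emph{singular} otherwise. We say that $\n$ \emph{carries no harmonic two-spheres} if every smooth harmonic map $\S^2\to\n$ is constant.

The study of \eqref{eq:flow} goes back to Hamilton \cite{Ham}, and for surfaces and arbitrary targets to Chang \cite{Chang}. Singularities can form in finite time \cite{CG,CD,CDY}. Building on Struwe's monotonicity formula \cite{Str}, Chen \cite{Chen} and Chen and Lin \cite{CL} proved \emph{partial} regularity up to the boundary in all dimensions. Their results bound the size of the singular set, but do not say whether it can meet $\partial\Omega$.

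Later work has, to our knowledge, left this question open. Poon \cite{Poon} analyzed type I singularities on strictly convex domains. Horihata \cite{Hor} obtained partial boundary regularity for spherical targets, and smoothness under a restriction on the range. The singularities constructed by D\'avila, del Pino and Wei \cite{DPW}, and with Pesce in dimension three \cite{DPPW}, are interior. Sire, Wei and Zheng \cite{SWZ} constructed boundary singularities under a \emph{free} boundary condition. They use bubbles defined on a half-plane, which do not exist for the Dirichlet problem.

{\bf Statement of results.}
The answer depends on the target.

\begin{theorem}\label{thm:reg}
Assume that $\n$ carries no harmonic two-spheres, and let $u\in C^\infty(\overline\Omega\times[0,T),\n)$ solve \eqref{eq:flow}. Then $u$ extends smoothly up to time $T$ on a full neighborhood of $\partial\Omega$.
\end{theorem}

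Write $x=(x',x_m)$. We call a set or a map \emph{invariant} if it depends only on $(|x'|,x_m)$. The outer unit normal of $\Omega$ is denoted by $\nu$.

\begin{theorem}\label{thm:sing}
Let $m\ge3$, and let $\Omega$ and $\vp\in C^\infty(\overline\Omega,\S^2)$ be invariant. Suppose that
\begin{equation}\label{eq:geom}
 \nu(x_0)\cdot(x_0',0)<0\quad\text{for some }x_0\in\partial\Omega .
\end{equation}
Then there are $T<\infty$ and a solution $u\in C^\infty(\overline\Omega\times[0,T),\S^2)$ of \eqref{eq:flow} whose singular set is an $(m-2)$-dimensional sphere contained in $\partial\Omega$. Moreover,
\[
 C^{-1}(T-t)^{-2}\le\|\nabla u(\cdot,t)\|_{L^\infty(\Omega)}\le C(T-t)^{-2}.
\]
\end{theorem}

Condition \eqref{eq:geom} holds for spherical shells, solid tori of revolution and suitably dented balls, and $\vp$ may be constant. The examples persist in any target containing a totally geodesic round two-sphere, such as $\S^n$, $n\ge2$, or $\mathbb{CP}^n$. Both theorems concern the first singular time. We do not treat weak continuations, and we do not know whether flows into $\S^2$ can have boundary singularities on convex domains.

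Theorem \ref{thm:reg} follows the scheme of \cite{Maz}. There, concentration of energy at the boundary is excluded first, by a method of Scheven \cite{Sch}. A boundary tangent map is then moved in the normal direction, as in \cite{HL}. The derivative of the energy is a first moment of the energy density, which has a sign. We show that this second step survives for the flow, for every target, once a Gaussian weight is inserted. Giga and Kohn \cite{GK} used a similar identity for semilinear equations. In the first step we have no comparison maps. We use instead the interior compactness theorem of Lin and Wang, unique continuation from the boundary, and Hardy's inequality. Vanishing boundary stress and Cauchy uniqueness were recently combined in a related way for Oseen--Frank minimizers \cite{DFWW}.

The first moment does not see energy lying at distance $o(\sqrt{T-t})$ from $\partial\Omega$, and this is where we look for a singularity. In Theorem \ref{thm:sing} an $(m-2)$-sphere of bubbles shrinks by mean curvature until it hits the boundary. When its distance from $\partial\Omega$ is $d$, the bubbles have size comparable to $d^2$. Del Pino, Musso and Wei \cite{PMW} found a mechanism of this kind for a semilinear heat equation, by gluing. Our proof uses the maximum principle and compactness instead. It relies on the favorable sign in the Bochner formula for the antiholomorphic energy, which is known from the study of almost holomorphic flows \cite{LY,SW}.

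{\bf Outline of the article.}
Section \ref{s:facts} collects the tools. Section \ref{s:comp} contains the compactness theorem. In Section \ref{s:tangent} we treat tangent flows and prove Theorem \ref{thm:reg}. Section \ref{s:sing} proves Theorem \ref{thm:sing} and is independent of the two sections before it. Three estimates of standard type are proved in the appendix.

{\bf Notation.}
We put $\varrho=\dist(\cdot,\partial\Omega)$, $e(u)=\frac12|\nabla u|^2$ and $w=u-\vp$, and we extend $\nu$ to a smooth vector field on $\overline\Omega$. Balls and the cylinders
\[
 P_r(x,t)=B_r(x)\times(t-r^2,t],\qquad Q_r(x,t)=B_r(x)\times(t-r^2,t+r^2)
\]
are tacitly intersected with the domain of the map in question, as are all domains of integration. Repeated indices are summed. Positive constants $c,C$ may change at each occurrence.

\section{Facts on regularity of the heat flow}\label{s:facts}

Smooth initial data that agree with $\vp$ on $\partial\Omega$ determine a unique solution of \eqref{eq:flow} for a short time \cite{Ham}. It has a continuous gradient, is smooth away from $\partial\Omega\times\{0\}$, and continues as long as its gradient is bounded. We use freely that a local gradient bound gives a H\"older bound for the gradient and then bounds for all derivatives, by the linear $L^p$ and Schauder estimates \cite{LSU}.

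Until the end of Section \ref{s:tangent}, except in Lemma \ref{le:osc}, $u$ is a fixed solution that is smooth on $\overline\Omega\times[0,T)$. Constants may depend on $\Omega,\n,\vp,T$ and $u(\cdot,0)$.

Given a center $(x_0,t_0)\in\overline\Omega\times(0,T+1]$ and a time $0\le t<\min(t_0,T)$, set
\[
 y=x-x_0,\quad \sigma=t_0-t,\quad G=\sigma^{-m/2}\exp\Big(-\frac{|y|^2}{4\sigma}\Big),\quad V=\partial_tu-\frac{y\cdot\nabla u}{2\sigma}.
\]
Then $GV=(\dv(G\nabla u))^\top$. For a smooth vector field $Y$, integration by parts gives
\begin{equation}\label{eq:rellich}
 \int_\Omega G\,V\cdot(Y\cdot\nabla u)=\int_\Omega\big(e(u)\dv(GY)-G\,\partial_kY^l\,\partial_ku\cdot\partial_lu\big)+\int_{\partial\Omega}G\,B(Y).
\end{equation}
Here, with ``tan'' denoting components tangent to $\partial\Omega$,
\[
 B(Y)=\tfrac12(Y\cdot\nu)\big(|\partial_\nu u|^2-|\nabla_{\rm tan}\vp|^2\big)+\partial_\nu u\cdot(Y_{\rm tan}\cdot\nabla\vp).
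\]
The next two lemmas are variants of results in \cite{Str,Chen,CL}. They and Lemma \ref{le:osc} are proved in Appendix \ref{a:proofs}.

\begin{lemma}[Monotonicity formula]\label{le:mono}
The function $\Phi(t)=\sigma\int_\Omega e(u)G$ satisfies
\begin{equation}\label{eq:mono}
 \Phi'+\frac\sigma2\int_\Omega|V|^2G\le C\sigma^{-4/5}(1+\Phi),
\end{equation}
with $C$ independent of the center. Consequently $\Phi\le C$, and for all $x\in\overline\Omega$, $t<T$, $r>0$,
\begin{equation}\label{eq:morrey}
 \int_{B_r(x)}|\nabla u(\cdot,t)|^2+\int_{P_r(x,t)}|\partial_tu|^2\le Cr^{m-2}.
\end{equation}
\end{lemma}

\begin{lemma}\label{le:eps}
There are $\eps_0,r_0,\theta>0$ with the following property. If $x_0\in\overline\Omega$, $r\le r_0$, $r^2\le t_0\le T$ and $\int_{P_r(x_0,t_0)}|\nabla u|^2\le\eps_0r^m$, then $|\nabla u|\le C/r$ on $Q_{\theta r}(x_0,t_0)$.
\end{lemma}

\begin{lemma}\label{le:osc}
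There are $\delta_0,C>0$, depending only on $\Omega,\n,\vp$, such that the following holds for every solution with continuous gradient. Let $r\le1$ and $|w|\le\delta\le\delta_0$ on $P_r(x,t)$. If $t\le r^2$, assume also that $|\nabla u(\cdot,0)|\le\delta/r$ on $B_r(x)$. Then $|\nabla u(x,t)|\le C(1+\delta/r)$.
\end{lemma}

We quote two further results, which are needed only for Theorem \ref{thm:reg}. The first is due to Lin and Wang. It appears in \cite{LW1} for the Ginzburg--Landau approximation; for the flow itself see also \cite{LW3} and \cite[Chapter 8]{LWbook}.

\begin{theorem}\label{thm:LW}
Assume that $\n$ carries no harmonic two-spheres. Let $u_j$ be smooth solutions of $\partial_tu=(\Delta u)^\top$ on an open set $U\subset\R^m\times\R$, converging weakly to $v$ in $W^{1,2}(U)$. Then the spatial gradients $\nabla u_j$ converge to $\nabla v$ strongly in $L^2_{loc}(U)$.
\end{theorem}

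The second is space-like unique continuation \cite{SS}. For vector-valued functions the Carleman estimate of \cite{SS} is applied to each component.

\begin{theorem}\label{thm:UC}
Let $U\subset\R^m\times\R$ be open and let $v,\nabla v,\nabla^2v,\partial_tv\in L^2_{loc}(U)$. Suppose that $|\partial_tv-\Delta v|\le b\,(|v|+|\nabla v|)$ with $b\in L^\infty_{loc}(U)$. If $v$ vanishes near $(x,t)\in U$, then it vanishes on the component of $U\cap(\R^m\times\{t\})$ containing $(x,t)$.
\end{theorem}

\section{Compactness at the boundary}\label{s:comp}

In this section $\n$ carries no harmonic two-spheres. We first show that a large gradient close to the boundary forces a large normal derivative on the boundary.

\begin{lemma}\label{le:flux}
For every $\delta>0$ there is $c>0$ such that, if $r:=\varrho(x)\le c$ and $r|\nabla u(x,t)|\ge\delta$, then
\[
 \int_{t-r^2}^t\int_{\partial\Omega\cap B_{2r}(x)}|\partial_\nu u|^2\ge c\,r^{m-1}.
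\]
\end{lemma}

\begin{proof}
Suppose that the claim fails for $c=1/j$ at $(x_j,t_j)$, and put $r_j=\varrho(x_j)$. Since $|\nabla u(x_j,t_j)|\to\infty$, we have $t_j\to T$. Let
\[
 u_j(y,s)=u(x_j+r_jy,\,t_j+r_j^2s),\qquad -1<s\le0 .
\]
Along a subsequence the rescaled domains converge smoothly to a half-space $H$ with $\dist(0,\partial H)=1$, and the boundary values converge smoothly to a constant $p$. By \eqref{eq:morrey} we may also assume that $u_j\rightharpoonup v$ in $W^{1,2}_{loc}$, and that $|\nabla u_j|^2\,dy\,ds$ converges to a Radon measure $\omega$.

Let $\mathcal R$ consist of those points of $\overline H\times(-1,0)$ that have a neighborhood on which $\nabla u_j$ is uniformly bounded for large $j$. Its complement $\Sigma$ is relatively closed. By Lemma \ref{le:eps}, $\omega(\overline{Q_r})\ge\eps_0r^m$ for all small cylinders centered on $\Sigma$. Hence a compact part of $\Sigma$ is covered by $O(r^{-m})$ cylinders of radius $r$. We integrate the $(m-1)$-dimensional Hausdorff content of its time slices and let $r\to0$. This gives $\h^{m-1}(\Sigma_s)=0$ for a.e.\ $s$. For such $s$ the set $H\setminus\Sigma_s$ is connected, and there is $y_0\in(\partial H\cap B_2)\setminus\Sigma_s$.

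On $\mathcal R$ the convergence is smooth, so $v$ solves the flow there. Near $(y_0,s)$ it satisfies $v=p$ on $\partial H$. By the choice of $(x_j,t_j)$ it also satisfies $\partial_\nu v=0$ there. We may therefore extend $v-p$ by zero across this piece of $\partial H$ and apply Theorem \ref{thm:UC}. It follows that $v(\cdot,s)=p$ on $H\setminus\Sigma_s$, so $v$ is constant.

Theorem \ref{thm:LW}, together with \eqref{eq:morrey} for times close to $0$, now yields $\int_{P_{1/2}(0,0)}|\nabla u_j|^2\to0$. By Lemma \ref{le:eps} the gradients are bounded, hence equicontinuous, on a smaller cylinder $P_\rho(0,0)$. Thus $\nabla u_j(0,0)\to0$, whereas $|\nabla u_j(0,0)|\ge\delta$.
\end{proof}

\begin{definition}
For $x_0\in\partial\Omega$ and $\lambda>0$ the \emph{rescaled flow} is
\[
 u_\lambda(y,s)=u(x_0+\lambda y,\,T+\lambda^2s),\qquad y\in\Omega_\lambda:=\lambda^{-1}(\Omega-x_0).
\]
We define $w_\lambda$ in the same way and put $\varrho_\lambda=\dist(\cdot,\partial\Omega_\lambda)$. Weak limits of $u_\lambda$ as $\lambda\to0$ are called \emph{boundary tangent flows}.
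\end{definition}

\begin{theorem}\label{thm:comp}
Suppose that for every compact $K\subset\R^m\times(-\infty,0)$
\begin{equation}\label{eq:weak}
 \int_K|\nabla u_\lambda|+\int_{K\cap(\partial\Omega_\lambda\times\R)}|\partial_\nu u_\lambda|^2\longrightarrow0\quad\text{as }\lambda\to0 .
\end{equation}
Then $\int_K|\nabla u_\lambda|^2\to0$ for every such $K$.
\end{theorem}

\begin{proof}
Fix $\eta\in C_c^\infty(\R^m\times(-\infty,0))$ and $\delta>0$. Let $E_\lambda$ be the subset of $\operatorname{spt}\eta$ on which $\varrho_\lambda|\nabla u_\lambda|\ge\delta$. Vitali's lemma gives points $(y_k,s_k)\in E_\lambda$ such that, with $r_k=\varrho_\lambda(y_k)$, the cylinders $Q_{2r_k}(y_k,s_k)$ are disjoint and the cylinders $Q_{10r_k}(y_k,s_k)$ cover $E_\lambda$. The radii are bounded independently of $\lambda$, so all the backward cylinders $P_{2r_k}(y_k,s_k)$ lie in a fixed compact set $K\subset\R^m\times(-\infty,0)$. For small $\lambda$, \eqref{eq:morrey} and Lemma \ref{le:flux} give
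\begin{equation}\label{eq:bad}
 \int_{E_\lambda}|\nabla u_\lambda|^2\le C\sum_kr_k^m\le C\sum_kr_k^{m-1}\le C\int_{K\cap(\partial\Omega_\lambda\times\R)}|\partial_\nu u_\lambda|^2\longrightarrow0 .
\end{equation}

The maps $w_\lambda$ are bounded and vanish on $\partial\Omega_\lambda$, and $|\nabla w_\lambda-\nabla u_\lambda|\le C\lambda$. By \eqref{eq:weak} and Poincar\'e's inequality they tend to zero in $L^1$, hence in $L^2$, on compact sets. We test $\Delta u_\lambda$ with $\eta^2w_\lambda$. Using $|\Delta u_\lambda|\le|\partial_su_\lambda|+C_\n|\nabla u_\lambda|^2$, then \eqref{eq:morrey} and \eqref{eq:bad}, we obtain
\[
 \int\eta^2|\nabla u_\lambda|^2\le C_\n\int\eta^2|w_\lambda||\nabla u_\lambda|^2+o(1)\le C_\n\delta\int\eta^2\frac{|w_\lambda|}{\varrho_\lambda}|\nabla u_\lambda|+o(1).
\]
Hardy's inequality is scale invariant, so
\[
 \int\frac{\eta^2|w_\lambda|^2}{\varrho_\lambda^2}\le C_\Omega\int|\nabla(\eta w_\lambda)|^2=C_\Omega\int\eta^2|\nabla u_\lambda|^2+o(1).
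\]
The choice $C_\n\delta\sqrt{C_\Omega}\le\frac12$ gives $\int\eta^2|\nabla u_\lambda|^2\to0$.
\end{proof}

\section{Tangent flows at the boundary}\label{s:tangent}

We now vary the flow in the normal direction. The following lemma holds for every target.

\begin{lemma}\label{le:tangent}
Condition \eqref{eq:weak} holds at every $x_0\in\partial\Omega$. In particular, all boundary tangent flows are constant.
\end{lemma}

\begin{proof}
Apply \eqref{eq:rellich} with center $(x_0,T)$ and $Y=\nu$. Since $\varrho(x)=-y\cdot\nu(x)+O(|y|^2)$ on $\overline\Omega$,
\[
 \dv(G\nu)\ge\frac{\varrho\,G}{2\sigma}-C\Big(1+\frac{|y|^2}\sigma\Big)G,\qquad B(\nu)\ge\tfrac12|\partial_\nu u|^2-C .
\]
The two leading terms have the same sign. By \eqref{eq:morrey} we have $\sigma\int_\Omega(1+|y|^2/\sigma)\,e(u)G\le C$, and also $\int_{\partial\Omega}G\le C\sigma^{-1/2}$. Multiplying \eqref{eq:rellich} by $2\sigma^{3/2}$ and using the Cauchy--Schwarz inequality, we find
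\[
 L(\sigma):=\sigma^{1/2}\int_\Omega\varrho\,e(u)G+\sigma^{3/2}\int_{\partial\Omega}|\partial_\nu u|^2G\le C\sigma\Big(\int_\Omega|V|^2G\Big)^{1/2}+C\sigma^{1/2}.
\]
Now \eqref{eq:mono} shows that $\int_0^TL^2\,d\sigma/\sigma<\infty$. Hence $\int_{\lambda^2/R}^{R\lambda^2}L\,d\sigma/\sigma\to0$ as $\lambda\to0$, for each $R>1$. After rescaling this says that
\[
 \int_K\varrho_\lambda|\nabla u_\lambda|^2+\int_{K\cap(\partial\Omega_\lambda\times\R)}|\partial_\nu u_\lambda|^2\longrightarrow0 .
\]
Finally, by \eqref{eq:morrey} the integral of $|\nabla u_\lambda|$ over $K\cap\{\varrho_\lambda<\delta\}$ is at most $C\sqrt\delta$, for every $\delta>0$. This proves \eqref{eq:weak}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:reg}]
Let $x_0\in\partial\Omega$. Lemma \ref{le:tangent} and Theorem \ref{thm:comp}, with \eqref{eq:morrey} for times close to $0$, give $\int_{P_1(0,0)}|\nabla u_\lambda|^2\to0$. By Lemma \ref{le:eps} the point $x_0$ is regular. Since $\partial\Omega$ is compact, the theorem follows.
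\end{proof}

\begin{remark}
For any target, a boundary singularity cannot be of type I. Indeed, if $\sqrt{T-t}\,|\nabla u|$ is bounded near $(x_0,T)$, then the conclusion of Theorem \ref{thm:comp} follows directly from \eqref{eq:weak}, and $x_0$ is regular.
\end{remark}

\section{Singularities at the boundary}\label{s:sing}

Let $\Omega$, $\vp$ and $x_0$ be as in Theorem \ref{thm:sing}. We regard invariant sets and maps as objects in the half-plane of the variables $(|x'|,x_m)$. There we choose an isometric complex coordinate $z=z_1+iz_2$ in which $x_0$ is the origin and the inner normal at $x_0$ is $i$. We write $\partial=\frac12(\partial_1-i\partial_2)$ and $\db=\frac12(\partial_1+i\partial_2)$. All integrals in this section are planar. The Laplacian of $\R^m$ becomes $\Delta=\Delta_z+X\cdot\nabla$, with $X=(m-2)\nabla\log|x'|$. Near the origin the flow reads
\[
 \partial_tu=\tau+X\cdot\nabla u,\qquad \tau:=\Delta_zu+|\nabla u|^2u .
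\]
Condition \eqref{eq:geom} says that $2\kappa:=X(0)\cdot\nabla\varrho(0)>0$.

Let $\Pi(v)=(2v,1-|v|^2)/(1+|v|^2)\in\C\times\R$ be the inverse stereographic projection, and write $u=\Pi(v)$, $\vp=\Pi(\psi)$. After a rotation of $\S^2$ we have $\vp(0)=\e_3$, so $\psi$ is smooth near $0$ and $\psi(0)=0$. Adding to $\psi$ a multiple of $\varrho$, cut off near $0$, does not change the boundary values. We may therefore assume that
\[
 \mu_*:=4\,\db\psi(0)\ne0 .
\]
From now on constants depend only on $\Omega$, $x_0$ and $\vp$, unless indicated otherwise.

The failure of $u$ to be holomorphic is measured by the tangent field
\[
 f=\partial_1u+u\times\partial_2u=2\,d\Pi_v(\db v),\qquad |f|=\frac{4|\db v|}{1+|v|^2}.
\]
With $J=u\cdot(\partial_1u\times\partial_2u)$ we have $|f|^2=|\nabla u|^2-2J$. Let $D$ be the covariant derivative along $u$. Direct differentiation gives
\begin{equation}\label{eq:tau}
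 \tau=D_1f-u\times D_2f=\partial_1f-\partial_2(u\times f)+|f|^2u .
\end{equation}
Since $D_tf=D_1\partial_tu+u\times D_2\partial_tu$ and $[D_1,D_2]f=-J\,u\times f$, it follows that
\begin{equation}\label{eq:f}
 D_tf=D_lD_lf+X^lD_lf-Jf+\partial_1X^l\,\partial_lu+\partial_2X^l\,u\times\partial_lu .
\end{equation}
Taking the product with $f$ and using Young's inequality, we get near the origin
\begin{equation}\label{eq:bochner}
 (\partial_t-\Delta)|f|^2\le|f|^4-\tfrac12|\nabla u|^2|f|^2+C .
\end{equation}

The initial map consists of $\vp$, a bubble at the point $i\eps$, and its mirror image. Let $z^*=z-2\varrho\nabla\varrho$ be the reflection in the boundary curve. Let $\zeta$ be a fixed cut-off function, equal to $1$ near $0$ and supported in a small neighborhood of $0$. For small $\eps>0$ put
\begin{equation}\label{eq:data}
 u(\cdot,0)=\Pi\Big(\psi+\zeta\,\mu_*\eps^2\Big(\frac1{z-i\eps}-\frac1{z^*-i\eps}\Big)\Big),
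\end{equation}
and $u(\cdot,0)=\vp$ outside the support of $\zeta$. This map is smooth and equals $\vp$ on $\partial\Omega$. Let $u$ be the maximal solution starting from it. By uniqueness $u$ is invariant.

We have $|z^*-i\eps|\ge\max(\eps,c|z|)$. Near $i\eps$ we can write $v(\cdot,0)=\mu_*\eps^2/(z-i\eps)+g$, where $|\nabla^lg|\le C_l\eps^{1-l}$ on $B_\eps(i\eps)$ and
\[
 \db g(i\eps)=\db\psi(0)-\mu_*/4+O(\eps)=O(\eps).
\]
Using the chart $1/v$ near the pole, we obtain the following properties at $t=0$, as $\eps\to0$.
\begin{itemize}
\item[(I1)] With $r=|z-i\eps|$, we have $|w|\le C\eps^2/r$ and $|\nabla u|\le C(1+\eps^2/r^2)$. Also $|f|\le C$ for $r\le\eps$.
\item[(I2)] In the variable $y=(z-i\eps)/\eps^2$, we have $u\to\Pi(\mu_*/y)$ and $f\to0$ in $C^\infty_{loc}(\C)$.
\item[(I3)] In the variable $y=(z-i\eps)/\eps$, we have $(v-\psi)/\eps\to\mu_*\Gamma$ locally smoothly away from $y=0$, up to the boundary, where
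\[
 \Gamma(y)=\frac1y-\frac1{\bar y-2i}.
\]
\end{itemize}

The \emph{center} of the bubble is the maximal smooth curve $a(t)$ in $\Omega$ with $a(0)=i\eps$, $u(a(t),t)=-\e_3$ and $J(a(t),t)>0$. It exists by the implicit function theorem, and
\begin{equation}\label{eq:adot}
 (\dot a+X(a))\cdot\nabla u=-\tau\quad\text{at }(a(t),t).
\end{equation}
We write $d=d(t)=\varrho(a(t))$ and $r=|z-a(t)|$.

Next we define a complex number that records the size and the rotation of the bubble. Choose near $0$ a smooth positive orthonormal frame $(n_1,n_2,\vp)$ which equals $(\e_1,\e_2,\e_3)$ at $0$. For $\xi\in\R^3$ put $\widehat\xi=\xi\cdot n_1+i\,\xi\cdot n_2$, so that $\widehat{\vp\times\xi}=i\widehat\xi$. Fix a smooth function $\chi$ with $\chi=1$ on $[0,\frac14]$ and $\chi=0$ on $[\frac12,\infty)$. Set
\[
 k=\chi\Big(\frac rd\Big)\frac{z-a}{r^2+d^4},\qquad Z(t)=\int k\,\widehat w,\qquad \mu(t)=\frac{Z(t)}{4\pi d^2\log(1/d)} .
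\]

\begin{definition}
Let $A=7(|\mu_*|+|\mu_*|^{-1})$. A time $t_1$ in the domain of $a$ is \emph{admissible} if, for all $t\in[0,t_1]$,
\begin{gather}
 |\dot a+X(0)|\le\kappa,\label{eq:B1}\\
 r|w|\le Ad^2\quad\text{and}\quad d^2|\nabla u|\le A\qquad\text{for }r\le d,\label{eq:B2}\\
 |\mu-\mu_*|\le|\mu_*|/2.\label{eq:B3}
\end{gather}
\end{definition}

As long as $a$ is near $0$, \eqref{eq:B1} implies $-4\kappa\le\dot d\le-\kappa/2$. For small $\eps$ and admissible $t$ we therefore have
\begin{equation}\label{eq:d}
 -4\kappa\le\dot d\le-\kappa/2,\qquad d\le\eps,\qquad t+|a(t)|\le C\eps .
\end{equation}

The time $0$ is admissible for small $\eps$, with strict inequalities. Indeed, $\Pi$ is $2$-Lipschitz, so \eqref{eq:data} gives $r|w|\le4|\mu_*|\eps^2$ for $r\le\eps$. It also gives $k\widehat w=(2+o(1))\mu_*\eps^2/r^2$ for $\eps^2\ll r\ll\eps$, whence $\mu(0)\to\mu_*$. By (I1) and (I2), $\eps^2\sup|\nabla u(\cdot,0)|\to2\sqrt2/|\mu_*|$. Finally $\dot a(0)\to-X(0)$ by (I2), \eqref{eq:tau} and \eqref{eq:adot}.

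We shall prove that all times remain admissible until the center reaches $\partial\Omega$. We start with the consequences of the maximum principle.

\begin{lemma}\label{le:outer}
Let $0<\eta\le1$. If $\eps$ is small enough, depending on $\eta$, then at all admissible times
\begin{itemize}
\item[(i)] $|w|\le C\min(\eps,\ d+\sqrt\eps\,\varrho)$ for $r\ge d$;
\item[(ii)] $|\nabla u|\le C_\eta(1+\sqrt\eps\,\varrho/d)$ for $r\ge\eta d$;
\item[(iii)] $|f|\le C$ for $r\le d$.
\end{itemize}
\end{lemma}

\begin{proof}
For (i) we work in $\R^m$. We have $(\partial_t-\Delta)w=|\nabla u|^2u+\Delta\vp$ and $w\cdot u=\frac12|w|^2$. Hence, where $w\neq0$,
\[
 (\partial_t-\Delta)|w|\le\tfrac12|w||\nabla u|^2+C,\qquad(\partial_t-\Delta)|w|^2\le(|w|^2-1)|\nabla u|^2+C .
\]
Thus $q=|w|+|w|^2$ satisfies $(\partial_t-\Delta)q\le C$ wherever $0<|w|\le\frac12$. On the parabolic boundary of the region $\{r>d\}$ we have $q\le C_1d(t)$, by (I1), \eqref{eq:B2} and the boundary condition. The maximum principle gives $q\le C_1\eps+Ct\le C\eps$ in this region, as long as $|w|\le\frac12$ there. By continuity this bound holds at all admissible times.

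In the part of the region where $\varrho<\sqrt\eps$, compare $q$ with
\[
 \bar q=C_1d(t)+M(2\sqrt\eps\,\varrho-\varrho^2).
\]
We have $(\partial_t-\Delta)\bar q\ge-4\kappa C_1+M(2-C\sqrt\eps)$, and $\bar q\ge M\eps$ on $\{\varrho=\sqrt\eps\}$. So $q\le\bar q$ if the constant $M$ is large. This proves (i).

For (ii) apply Lemma \ref{le:osc} with radius $\eta d/4$. Over the corresponding time interval $a$ and $d$ change by $O(d^2)$. By (i), \eqref{eq:B2} and (I1), the hypotheses hold with $\delta=C_\eta\min(\eps,d+\sqrt\eps\varrho)$.

By (ii) with $\eta=1$ and by (I1), $|f|^2\le C_2$ on the parabolic boundary of the tube $\{r<d\}$. By \eqref{eq:bochner}, $|f|^2$ is bounded in the tube by the solution of $b'=b^2+C$, $b(0)=C_2$. Since $t\le C\eps$, (iii) follows.
\end{proof}

The next lemma describes the solution at the scales $d^2$ and $d$, and in between. In it, and in Lemma \ref{le:ode}, we consider a sequence $\eps_j\to0$ and admissible times $t_j$ for the corresponding solutions. We omit the index $j$ from the maps. All quantities are evaluated at $t_j$ unless another time is shown.

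\begin{lemma}\label{le:profile}
Along a subsequence $\mu(t_j)$ converges to some $\mu_\infty\ne0$, and the following hold.
\begin{itemize}
\item[(a)] In the variable $y=(z-a)/d^2$, we have $u\to\Pi(\mu_\infty/y)$ and $f\to0$ in $C^1_{loc}(\C)$.
\item[(b)] In the variable $y=(z-a)/d$, we have $(v-\psi)/d\to\mu_\infty\Gamma$ in $C^1(\{\eta\le|y|\le1\})$ for every $\eta>0$.
\item[(c)] For $R\ge4A$ the function $h=d^{-2}(z-a)(v-\psi)$ satisfies
\[
 \limsup_{j\to\infty}\ \sup_{Rd^2\le r\le d/R}|h-\mu_\infty|\le C/R .
\]
\end{itemize}
\end{lemma}

\begin{proof}
\textsc{Step 1: The scale $d^2$.}
Let $U_j(y,s)$ and $f_j(y,s)$ be the values of $u$ and $f$ at $(a+d^2y,\,t_j+d^4s)$, for $-t_j/d^4\le s\le0$. We may assume that $t_j/d^4\to s_1\in[0,\infty]$. If $s_1<\infty$, then $d/\eps\to1$ and $|a-i\eps|\le Cd^4$, so the initial values converge as in (I2).

By \eqref{eq:B2} the gradients of $U_j$ are locally uniformly bounded, and hence so are all derivatives. The fields $f_j$ are bounded by Lemma \ref{le:outer}(iii). By \eqref{eq:f} they solve linear systems whose principal part is the heat operator, whose coefficients are bounded in $C^\infty_{loc}$, and whose source terms are $O(d^2)$. So a subsequence of $(U_j,f_j)$ converges locally smoothly to a limit $(U,f_\infty)$.

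Since $\partial_1U+U\times\partial_2U=\lim d^2f_j=0$, the map $U$ is holomorphic in $y$. It is therefore independent of $s$. Moreover $U(0)=-\e_3$ and $|U-\e_3|\le A/|y|$. By \eqref{eq:B2}, the preimages of $-\e_3$ in the disc $\{r\le d(t)\}$ lie in $\{r\le Ad(t)^2\}$ at every admissible time. The degree of $u(\cdot,t)$ on this disc at the value $-\e_3$ is thus constant in $t$, and it equals $1$ at $t=0$. So the meromorphic function $\Pi^{-1}\circ U$ has exactly one pole, which is simple and lies at $0$, and it vanishes at infinity. We conclude that $U=\Pi(\mu_1/y)$ for some $\mu_1\ne0$.

By \eqref{eq:bochner}, the bounded function $F=|f_\infty|^2$ satisfies
\[
 \partial_sF\le\Delta_yF-\tfrac12|\nabla U|^2F .
\]
If $s_1<\infty$, then $F$ vanishes initially, so $F=0$. If $s_1=\infty$, let $\Theta(y,s)$, $s\ge0$, be the bounded solution of the corresponding equation with $\Theta(\cdot,0)=1$. By comparison, $F(\cdot,0)\le(\sup F)\,\Theta(\cdot,s)$ for every $s$. As $s\to\infty$, $\Theta$ decreases to a nonnegative solution of $\Delta_y\Theta_\infty=\frac12|\nabla U|^2\Theta_\infty$. A bounded subharmonic function on the plane is constant, so $\Theta_\infty=0$. In both cases $f_\infty(\cdot,0)=0$. This proves (a) with $\mu_1$ in place of $\mu_\infty$.

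\textsc{Step 2: The scale $d$.}
Let $W_j(y,s)=d^{-1}(v-\psi)(a+dy,\,t_j+d^2s)$, and assume that $t_j/d^2\to s_2\in[0,\infty]$. The spatial domains converge to $H=\{\operatorname{Im}y>-1\}$, and $W_j$ vanishes on their boundaries. By Lemma \ref{le:outer} and \eqref{eq:B2}, on bounded sets away from $y=0$ the functions $W_j$ and $\nabla W_j$ are bounded, and $(\partial_s-\Delta_y)W_j=O(d)$. If $s_2<\infty$, the initial values converge as in (I3). So along a subsequence $W_j$ and $\nabla W_j$ converge uniformly on such sets. The limit $W$ solves the heat equation for $y\ne0$ and satisfies
\[
 W=0\ \text{ on }\partial H,\qquad|W|\le C(1+|y|^{-1}),\qquad|\db W|\le C\ \text{ for }0<|y|<1 .
\]
The bound at infinity holds because the term $\sqrt\eps\,\varrho$ in Lemma \ref{le:outer}(i) disappears in the limit.

By the Cauchy--Pompeiu formula, $W=\mu_2(s)/y+O(1)$ near $y=0$, uniformly in $s$. In particular $\mu_2$ is bounded and continuous. In two space dimensions the line $\{y=0\}$ is removable for bounded solutions of the heat equation, so $\db W$ extends smoothly across it. Then $\partial_sW=4\partial\db W$ is locally bounded near this line, which forces $\mu_2$ to be constant.

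It follows that $W-\mu_2\Gamma$ is a bounded solution of the heat equation in $H$ that vanishes on $\partial H$. If $s_2<\infty$, then (I3) shows that $\mu_2=\mu_*$ and that this solution vanishes initially. If $s_2=\infty$, we apply odd reflection and Liouville's theorem. In both cases $W=\mu_2\Gamma$. This proves (b) with $\mu_2$ in place of $\mu_\infty$.

\textsc{Step 3: The intermediate region.}
On the annulus $\{Rd^2\le r\le d/R\}$ we have $|w|\le\frac14$, hence $|v|\le1$. Lemma \ref{le:outer}(iii) gives $|\db h|\le C/(Rd)$ there. Subtracting the Cauchy transform of $\db h$, we write $h=h_0+O(R^{-2})$ with $h_0$ holomorphic in the annulus. On the inner circle $h\to\mu_1$ by Step 1. On the outer circle $h\to\mu_2+O(1/R)$ by Step 2. The means of $h_0$ over the two circles coincide, and $R$ is arbitrary. So $\mu_1=\mu_2=:\mu_\infty$, and the maximum principle for $h_0-\mu_\infty$ gives (c).

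It remains to find the limit of $\mu(t_j)$. On the annulus $|v|+|\psi|\le C/R+o(1)$. By (c),
\[
 k\widehat w=\big(2\mu_\infty+O(1/R)+o(1)\big)\frac{d^2}{r^2}
\]
there. By \eqref{eq:B2}, the rest of the disc contributes at most $C_Rd^2$ to $Z$. We divide by $4\pi d^2\log(1/d)$, and let first $j\to\infty$ and then $R\to\infty$. This gives $\mu(t_j)\to\mu_\infty$.
\end{proof}

We can now derive the laws of motion of the bubble.

\begin{lemma}\label{le:ode}
Along the subsequence of Lemma \ref{le:profile},
\[
 \dot a\longrightarrow-X(0),\qquad 2d^2\log(1/d)\,\dot\mu\longrightarrow\mu_*-\mu_\infty .
\]
\end{lemma}

\begin{proof}
By (a) and \eqref{eq:tau}, at the point $a$ we have $d^2\tau\to0$, while $d^2\nabla u$ tends to a matrix of rank two. The first claim follows from \eqref{eq:adot}.

The function $k$ is supported in $\{r\le d/2\}$. On this disc
\[
 |k|+d\,|\partial_dk|\le\frac C{r+d^2},\qquad|\nabla k|\le\frac C{(r+d^2)^2},\qquad|w|\le\frac{Cd^2}{r+d^2},
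\]
where $\partial_d$ is the derivative in the parameter $d$. Hence
\begin{equation}\label{eq:kernel}
 \int|k|+\int|\partial_dk||w|\to0,\qquad\int_{\{r\ge Rd^2\}}|\nabla k||w|\le\frac C{1+R}\quad\text{for }R\ge0 .
\end{equation}
We differentiate $Z$, using $\partial_tk=-\dot a\cdot\nabla k+\dot d\,\partial_dk$ and $\partial_tw=\tau+X\cdot\nabla w+X\cdot\nabla\vp$. We insert the second expression for $\tau$ from \eqref{eq:tau} and integrate by parts. Since $f$ is bounded, all terms in which $k$ is not differentiated tend to zero by \eqref{eq:kernel}. These include the terms with derivatives of the frame. We are left with
\[
 \dot Z=-\int\big((\dot a+X)\cdot\nabla k\big)\widehat w-\int\big(\partial_1k\,\widehat f-\partial_2k\,\widehat{u\times f}\big)+o(1).
\]
The first integral tends to zero by the first claim and \eqref{eq:kernel}. In the second, $\widehat{u\times f}=i\widehat f+O(|w||f|)$. The error $\int|\nabla k||w||f|$ tends to zero by \eqref{eq:kernel}, because $f$ is bounded and tends to zero on $\{r\le Rd^2\}$ for every $R$. Therefore
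\[
 \dot Z=-2\int\partial k\,\widehat f+o(1),\qquad\partial k=\chi\Big(\frac rd\Big)\frac{d^4}{(r^2+d^4)^2}+\chi'\Big(\frac rd\Big)\frac r{2d(r^2+d^4)} .
\]
The first summand of $\partial k$ has integral at most $C/(1+R^2)$ over $\{r\ge Rd^2\}$, so it contributes $o(1)$ for the same reason. On the support of the second summand, (b) gives, with $y=(z-a)/d$,
\[
 \widehat f\longrightarrow4\big(\db\psi(0)+\mu_\infty\db\Gamma\big)=\mu_*+\frac{4\mu_\infty}{(\bar y-2i)^2}.
\]
This function is harmonic in the unit disc, so its mean over circles centered at $0$ is $\mu_*-\mu_\infty$. Consequently
\[
 \dot Z\longrightarrow-(\mu_*-\mu_\infty)\int\frac{\chi'(|y|)}{|y|}=2\pi(\mu_*-\mu_\infty).
\]
The time derivative of $d^2\log(1/d)$ tends to zero by \eqref{eq:d}. The second claim follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sing}]
We claim that for small $\eps$, at every admissible time, the inequalities \eqref{eq:B1}--\eqref{eq:B3} are strict and $d^4J(a,t)\ge A^{-2}$. It suffices to verify this for large $j$ along any sequence as in Lemma \ref{le:profile}. By \eqref{eq:B3} we have $\frac12|\mu_*|\le|\mu_\infty|\le\frac32|\mu_*|$.

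Strictness in \eqref{eq:B1} follows from Lemma \ref{le:ode}. By (a), $d^4J(a,t_j)\to4/|\mu_\infty|^2>A^{-2}$. Since $\Pi$ is $2$-Lipschitz and $|y\Gamma(y)|\le2$ for $|y|\le1$, statements (a)--(c) give
\[
 \limsup_{j\to\infty}\ \sup_{r\le d}\frac{r|w|}{d^2}\le4|\mu_\infty|<A .
\]
At points with $r/d^2$ bounded, (a) gives $\limsup d^2|\nabla u|\le2\sqrt2/|\mu_\infty|<A$. At points with $r\le d$ and $r/d^2\to\infty$ we apply Lemma \ref{le:osc} with radius $d^2$. By \eqref{eq:B2}, Lemma \ref{le:outer}(i) and (I1) we may take $\delta\to0$, so $d^2|\nabla u|\to0$. Thus \eqref{eq:B2} is strict.

Suppose that equality holds in \eqref{eq:B3} at the times $t_j$. Then $t_j>0$, and the derivative of $|\mu-\mu_*|^2$ at $t_j$ is nonnegative. But Lemma \ref{le:ode} gives
\[
 d^2\log(1/d)\,\partial_t|\mu-\mu_*|^2\longrightarrow-|\mu_\infty-\mu_*|^2=-|\mu_*|^2/4<0 .
\]
This contradiction proves the claim.

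Fix a small $\eps$. By the claim and \eqref{eq:d}, the admissible times form an interval $[0,T)$ with $0<T\le C\eps$. By \eqref{eq:B1} the center has a limit $a_T$ as $t\to T$. By \eqref{eq:B2} and Lemma \ref{le:outer}(ii), $|\nabla u|\le C/d^2$ in all of $\Omega$.

If $a_T$ were an interior point, the gradient would stay bounded and $u$ would continue past $T$. The lower bound for $J$ would allow $a$ to continue as well, and $T$ would be admissible. Hence $a_T\in\partial\Omega$. By \eqref{eq:d}, $d(t)$ is then comparable to $T-t$.

We have $u=-\e_3$ at $r=0$ and $|w|\le\frac12$ at $r=2Ad^2$. So the maximum of $|\nabla u|$ over $\{r\le2Ad^2\}$ is at least $c/d^2$. This gives the blow-up rate, and shows that the $(m-2)$-sphere in $\partial\Omega$ represented by $a_T$ is singular. Every other point of $\overline\Omega$ has a neighborhood that lies in $\{r\ge d\}$ for $t$ close to $T$. There $|w|\le C\eps$, so the point is regular by Lemma \ref{le:osc}. Finally, we move the initial time slightly forward, so that the solution is smooth on $\overline\Omega\times[0,T)$.
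\end{proof}

\appendix
\section{}\label{a:proofs}

\begin{proof}[Proof of Lemma \ref{le:mono}]
Since $\partial_tu=0$ on $\partial\Omega$,
\[
 \Phi'=\int_\Omega\Big(\frac{m-2}2-\frac{|y|^2}{4\sigma}\Big)e(u)G-\sigma\int_\Omega|V|^2G-\frac12\int_\Omega G\,V\cdot(y\cdot\nabla u).
\]
By \eqref{eq:rellich} with $Y=y$, this equals $-\sigma\int_\Omega|V|^2G-\frac12\int_{\partial\Omega}GB(y)$. The exterior ball condition gives $y\cdot\nu\ge-C|y|^2$ on $\partial\Omega$, so $-B(y)\le C|y|^2|\partial_\nu u|^2+C$. By \eqref{eq:rellich} with $Y=|y|^2\nu$ and Young's inequality, for every $\delta>0$,
\[
 \int_{\partial\Omega}|y|^2|\partial_\nu u|^2G\le\delta\sigma\int_\Omega|V|^2G+C_\delta\int_\Omega\Big(|y|+\frac{|y|^3}\sigma\Big)e(u)G+C\sigma^{-1/2}.
\]
For $|y|\le\sigma^{2/5}$ the bracket is at most $C\sigma^{1/5}$. Elsewhere its product with $G$ is bounded. Since the total energy does not increase, a small choice of $\delta$ gives \eqref{eq:mono}.

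As $\Phi(0)\le C$ and $\sigma^{-4/5}$ is integrable, $\Phi\le C$. The center $(x,t+r^2)$ gives the bound for the first term in \eqref{eq:morrey} when $r\le1$, and for $r>1$ the energy bound suffices. The second term is then estimated by integrating in time the local energy inequality
\[
 \partial_t\int\eta^2e(u)+\frac12\int\eta^2|\partial_tu|^2\le2\int|\nabla\eta|^2|\nabla u|^2 . \qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma \ref{le:eps}]
Choose $t'$ with $8\theta^2r^2<t_0-t'<9\theta^2r^2$ and $\int_{B_r(x_0)}|\nabla u(\cdot,t')|^2\le\eps_0\theta^{-2}r^{m-2}$. Let $(x,t)\in Q_{2\theta r}(x_0,t_0)$ and $\rho\le\theta r$, and consider $\Phi$ with center $(x,t+\rho^2)$. Estimating the Gaussian tail by \eqref{eq:morrey}, we get $\Phi(t')\le C\theta^{-m}\eps_0+C\exp(-c/\theta^2)$. By \eqref{eq:mono}, the quantity
\begin{equation}\label{eq:small}
 \rho^{2-m}\int_{B_\rho(x)}|\nabla u(\cdot,t)|^2
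\end{equation}
is as small as we please, provided that first $\theta$ and then $\eps_0$ and $r_0$ are chosen small.

Suppose that $|\nabla u|$ exceeds a large multiple of $1/(\theta r)$ somewhere in $Q_{\theta r}(x_0,t_0)$. Starting there, move from a point $p$ to a point of $P_{1/|\nabla u(p)|}(p)$ at which $|\nabla u|$ is more than twice as large, for as long as this is possible. The process stops at some $(x,t)\in Q_{2\theta r}(x_0,t_0)$. With $\rho=1/|\nabla u(x,t)|\le\theta r$ we then have $|\nabla u|\le2/\rho$ on $P_\rho(x,t)$. The H\"older estimate for the gradient bounds \eqref{eq:small} from below by a fixed constant, a contradiction.
\end{proof}

\begin{proof}[Proof of Lemma \ref{le:osc}]
Since $w$ vanishes on $\partial\Omega$, the linear theory gives, for $\rho\le1$,
\[
 |\nabla w(p)|\le C\Big(\rho^{-1}\sup_{P_\rho(p)}|w|+\rho\sup_{P_\rho(p)}|\partial_tw-\Delta w|+\sup_{P_\rho(p)\cap\{t=0\}}|\nabla w|\Big).
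\]
Moreover $|\partial_tw-\Delta w|\le C(1+|\nabla w|^2)$. For $p\in P_r(x,t)$ let $\gamma(p)$ be $r$ minus the parabolic distance from $p$ to $(x,t)$, and put $M=\sup\gamma|\nabla w|$. Taking $\rho=\vartheta\gamma(p)$ with $0<\vartheta\le\frac12$, we obtain
\[
 M\le C_0(\delta/\vartheta+\vartheta M^2+r).
\]
If $C_0M\le1$, the choice $\vartheta=\frac12$ gives $M\le C(\delta+r)$. Otherwise the choice $\vartheta=1/(2C_0M)$ gives $M\le4C_0r$, provided that $\delta\le1/(8C_0^2)$. Since $r|\nabla w(x,t)|\le M$, the lemma follows.
\end{proof}

\end{document}
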